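\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\newlist{paragraphlist}{enumerate}{1}
\setlist[paragraphlist,1]{leftmargin=*,label={\bfseries \arabic*}}

\title{Hodge-Riemann relations for mixed volumes and Merris' conjecture on permanents.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\bC{\mathbf{C}}
\def\per{\operatorname{per}}
\def\qed{ Q.E.D. }

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We deduce from the Hodge-Riemann relations a sharp bound for the spectral radius of a matrix of mixed volumes. It implies the 1973 conjecture of R. Merris on permanents of doubly stochastic matrices, in a stronger form. The same method settles, in every dimension, the Averkov-Borger-Soprunov conjecture on the volume of a Minkowski sum.
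\end{abstract}

\section{Introduction.}\label{S:introduction}
\begin{paragraphlist}
\item In 1973 R. Merris \cite{merris} conjectured that every doubly stochastic $n\times n$ matrix $A$ satisfies
\begin{equation}\label{E:merris}
\min_{1\leq i\leq n}\ \sum_{l=1}^n \per A(l|i)\leq n\cdot \per A,
\end{equation}
where $A(l|i)$ is $A$ with row $l$ and column $i$ removed. This is Conjecture 18 in Minc's list of open problems on permanents \cite{minc}, \cite{cheon-wanless}. We prove it here by means of a new inequality for mixed volumes.

Some notation is needed. Given convex compact sets $K_1,\dots,K_n$ and $I\subset\{1,\dots,n\}$, we write $K_I$ for the tuple $(K_i)_{i\in I}$, and $K_{\hat l}$ for the tuple of all the sets except $K_l$. The mixed volume is denoted by $V$. For a matrix $A$, let $\sigma_j(A)$ be the sum of the permanents of all its $j\times j$ submatrices, with $\sigma_0=1$. Let $A^i$ be $A$ with column $i$ removed.

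\begin{theorem}\label{T:main}
Let $n\geq 2$.

(1) (a) For any convex compact sets $K_1,\dots,K_n\subset\RR^n$ the spectral radius of the matrix
$$\big(V(K_{\hat l},K_k)\big)_{l,k=1}^n$$
does not exceed $n\,V(K_1,\dots,K_n)$.

(b) If the $K_i$ have smooth boundaries of positive Gauss curvature, then this bound is attained exactly when they are all homothetic.

(2) (a) Let $A$ be a non-negative $n\times n$ matrix with all row sums equal to 1. Then for every $1\leq j\leq n$
\begin{equation}\label{E:merris-j}
\min_{1\leq i\leq n}\sigma_{j-1}(A^i)\leq \frac{j}{n-j+1}\,\sigma_j(A).
\end{equation}
The case $j=n$ is (\ref{E:merris}), so Merris' conjecture is true.

(b) If moreover $A$ has positive entries, then (\ref{E:merris}) is an equality exactly when all the entries are $1/n$.

(3) (a) Let $K_1,\dots,K_n\subset\RR^n$ be convex bodies of volume at least 1, and let $m=V(K_1,\dots,K_n)$. Then for every $1\leq p\leq n$
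$$vol(K_1+\dots+K_p)\leq (m+p-1)^n.$$

(b) For $p=n$ equality holds exactly when, up to order and translations, the bodies are $mK,K,\dots,K$ with $vol(K)=1$.
\end{theorem}

\begin{remark}
(1) In part (2) nothing is assumed about the column sums. Positivity is needed in (2)(b). Indeed, let $P$ be the matrix of a cyclic permutation of length $n$ and $A=(I+P)/2$. Then $\per A$ and all the $\per A(l|i)$ are equal to $2^{1-n}$.

(2) The minimum in (\ref{E:merris-j}) cannot be replaced by the average over $i$, even for doubly stochastic $A$. The averaged inequality is the Holens-\DJ okovi\'c conjecture
\begin{equation}\label{E:HD}
\sigma_j(A)\geq \frac{(n-j+1)^2}{nj}\,\sigma_{j-1}(A),
\end{equation}
which was disproved by Wanless \cite{wanless}. Theorem \ref{T:orders}(b) below is a version of it which is true for general convex bodies.

(3) Part (3)(a) was conjectured by Averkov, Borger, and Soprunov \cite{abs}. They proved it for $n=2,3$. In general they obtained the bound $O(m^n)$, improving Esterov's $O(m^{2^n})$ \cite{esterov}.
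\end{remark}

\item Mixed volumes entered the theory of permanents with the solution of van der Waerden's conjecture by Egorychev \cite{egorychev} and Falikman \cite{falikman}, see also \cite{van-lint}. Gurvits \cite{gurvits} later extended their theorem to arbitrary convex bodies. Merris' conjecture was not settled by these developments. It is recorded as open in the survey \cite{cheon-wanless}. The only results on it known to me are under additional assumptions on $A$, see e.g. \cite{subramanian}.

Hodge-Riemann relations for valuations on convex sets were introduced by Kotrbat\'y \cite{kotrbaty} and proven in full by Bernig, Kotrbat\'y, and Wannerer \cite{bkw}. Alesker \cite{alesker} turned them into a source of geometric inequalities. One combines the given bodies into a primitive element, and reads the sign of its square as an inequality for mixed volumes, possibly in a product of two spaces. Our argument resembles this scheme, and needs the relations in degree one only.

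We build a primitive element for every pair of the given bodies. The inequality obtained from one pair is classical (\cite{schneider}, Section 7.4). The new observation is that a single system of weights works for all the pairs at once, and conjugates the matrix in Theorem \ref{T:main}(1) to a matrix whose symmetric part has bounded entries.

Part (3) is derived from the Brunn-Minkowski inequality and the above theorem of Gurvits. Our method gives a short new proof of the latter (Corollary \ref{C:vdW}).

\item Section \ref{S:background} collects the known facts which we use, and Section \ref{S:proofs} is devoted to the proofs. The three parts of Theorem \ref{T:main} are contained in Theorems \ref{T:spectral}, \ref{T:merris}, and \ref{T:sum} respectively.
\end{paragraphlist}

\section{Background.}\label{S:background}
\begin{paragraphlist}
\item Our reference for convexity is \cite{schneider}. The mixed volume on $\RR^N$ is symmetric, non-negative, continuous, and Minkowski linear in each argument. It is normalized by $V(K,\dots,K)=vol(K)$, and it is positive on \emph{convex bodies}, i.e. convex compact sets with non-empty interior. We identify a set with its support function and extend $V$ linearly to differences of support functions. The symbol $K[i]$ stands for $i$ copies of $K$.

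A convex body will be called \emph{regular} if its boundary is smooth and has positive Gauss curvature. Every non-empty convex compact set is a limit of regular bodies.

\item The following theorem is the Hodge-Riemann relation in degree one. A function $\xi$ satisfying its hypothesis is called \emph{primitive}.
\begin{theorem}\label{T:HR}
Let $L,A_1,\dots,A_{N-2}\subset \RR^N$ be regular bodies. Let $\xi$ be a difference of support functions of regular bodies such that
$$V(\xi,L,A_1,\dots,A_{N-2})=0.$$
Then $V(\xi,\xi,A_1,\dots,A_{N-2})\leq 0$, with equality only if $\xi$ is a linear function.
\end{theorem}
In the language of valuations this is in \cite{kotrbaty-wannerer}. It also follows from the Alexandrov-Fenchel inequality and its equality case (\cite{schneider}, Theorems 7.3.1 and 7.6.8). One applies them to $L$ and to $\xi+tL$, which is a regular body for large $t$.

\item We will use the Brunn-Minkowski inequality
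$$vol(A+B)^{1/N}\geq vol(A)^{1/N}+vol(B)^{1/N}.$$
For convex bodies it is an equality only if $A$ and $B$ are homothetic (\cite{schneider}, Theorem 7.1.1). We will also use a standard consequence of the Alexandrov-Fenchel inequality (\cite{schneider}, Section 7.3):
\begin{equation}\label{E:geom-mean}
V(A_1,\dots,A_N)^N\geq vol(A_1)\cdots vol(A_N).
\end{equation}

\item Let $\iota_1\colon \RR^d\to\RR^d\times\RR^r$ and $\iota_2\colon\RR^r\to\RR^d\times\RR^r$ be the coordinate imbeddings, and let $D=[0,1]^r$.
\begin{example}\label{EX:product}
Let $A_1,\dots,A_q\subset\RR^d$ be convex compact sets. The mixed volume
$$V(\iota_1A_1,\dots,\iota_1A_q,\iota_2D[d+r-q])$$
vanishes unless $q=d$. For $q=d$ it equals $\binom{d+r}{d}^{-1}V(A_1,\dots,A_d)$. This follows by comparing coefficients in
$$vol\Big(\sum_i t_i\,\iota_1A_i+s\,\iota_2D\Big)=s^r\,vol\Big(\sum_i t_iA_i\Big).$$
\end{example}

\item Permanents are mixed volumes of boxes.
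\begin{example}\label{EX:boxes}
Let $A=(a_{ki})$ be a non-negative $n\times n$ matrix, and let $K_k=\prod_{i=1}^n[0,a_{ki}]$ be the box given by its $k$th row. Then $vol(\sum_k t_kK_k)=\prod_i\sum_k t_ka_{ki}$. Hence
$$n!\,V(K_1,\dots,K_n)=\per A.$$
\end{example}
For permanents the strict form of Theorem \ref{T:HR} is due to Alexandrov.
\begin{theorem}[\cite{alexandrov}, see also \cite{van-lint}]\label{T:HR-per}
Let $x,a_1,\dots,a_{n-2}\in\RR^n$ have positive coordinates. If $0\ne\xi\in\RR^n$ satisfies $\per(\xi,x,a_1,\dots,a_{n-2})=0$, then
$$\per(\xi,\xi,a_1,\dots,a_{n-2})<0.$$
\end{theorem}

\item Let $a=(a_{lk})$ be a non-negative square matrix. By the Perron-Frobenius theorem its spectral radius $\rho(a)$ is an eigenvalue with a non-negative eigenvector $x$. If $a$ is positive, so is $x$. Summing the coordinates in $ax=\rho(a)x$ gives
\begin{equation}\label{E:column}
\min_k\sum_l a_{lk}\leq\rho(a).
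\end{equation}
\end{paragraphlist}

\section{Proof of the main results.}\label{S:proofs}
Throughout this section $n\geq 2$. Let $U_1,\dots,U_n,L$ be convex compact sets in $\RR^N$, $N\geq n$, and let $\bC$ be a tuple of $N-n$ further convex compact sets. Put
\begin{equation}\label{E:notation}
v=V(U_1,\dots,U_n,\bC),\qquad w_{lk}=V(U_{\hat l},U_k,\bC),\qquad y_l=V(U_{\hat l},L,\bC).
\end{equation}
Note that $w_{kk}=v$ for every $k$.

\begin{lemma}\label{L:primitive}
For all $k,l$ one has
\begin{equation}\label{E:pair}
y_k^2\,w_{lk}+y_l^2\,w_{kl}\leq 2y_ky_l\,v.
\end{equation}
If all the sets are regular bodies, then equality implies that $U_k$ and $U_l$ are homothetic.
\end{lemma}
{\bf Proof.} For $k=l$ there is nothing to prove, so let $k\ne l$. By continuity it suffices to treat regular bodies. Consider the symmetric bilinear form
$$Q(\bullet,\bullet)=V\big(\bullet,\bullet,(U_i)_{i\ne k,l},\bC\big).$$
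By (\ref{E:notation}) we have
$$Q(U_k,U_l)=v,\qquad Q(U_k,U_k)=w_{lk},\qquad Q(U_l,U_l)=w_{kl},$$
$$Q(U_k,L)=y_l,\qquad Q(U_l,L)=y_k.$$
Set $\xi=y_kU_k-y_lU_l$. Then $Q(\xi,L)=y_ky_l-y_ly_k=0$, so $\xi$ is primitive. Theorem \ref{T:HR} gives
$$0\geq Q(\xi,\xi)=y_k^2\,w_{lk}-2y_ky_l\,v+y_l^2\,w_{kl}.$$
If equality holds then $\xi$ is linear, i.e. $y_kU_k$ is a translate of $y_lU_l$. The numbers $y_k,y_l$ are positive, so $U_k$ and $U_l$ are homothetic.\qed

\medskip

The next computation lets us apply Lemma \ref{L:primitive} to sums of mixed volumes over subsets of a given size. Let $K_1,\dots,K_n\subset \RR^d$ be convex compact sets and $1\leq j\leq\min(n,d)$. Let $\bC$ now be a tuple of $d-j$ convex compact sets in $\RR^d$. For a convex compact set $M\subset\RR^d$ define
$$s_j=\sum_{|I|=j}V(K_I,\bC),\qquad s_{j-1}(M)=\sum_{|I|=j-1}V(K_I,M,\bC),$$
where $I$ runs over subsets of $\{1,\dots,n\}$.

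\begin{lemma}\label{L:product}
Let $r=n-j$ and $c=\binom{d+r}{d}^{-1}$. In $\RR^d\times\RR^r$ consider the sets
$$U_k=\iota_1K_k+\iota_2D,\qquad L=\iota_2D$$
and the tuple $\iota_1\bC$. Then the quantities (\ref{E:notation}) satisfy
$$v=c\,s_j,\qquad \sum_{l=1}^n w_{lk}=c\big((r+1)\,s_{j-1}(K_k)+r\,s_j\big),$$
$$y_l=c\sum_{|I|=j,\ l\notin I}V(K_I,\bC).$$
\end{lemma}
{\bf Proof.} Expand each mixed volume by linearity. By Example \ref{EX:product} a term can be non-zero only if exactly $j$ of the $n$ arguments outside $\iota_1\bC$ are of the form $\iota_1K_i$. This gives the formulas for $v$ and $y_l$.

In $w_{lk}$ the additional argument $U_k$ contributes either $\iota_1K_k$ or $\iota_2D$. Hence
$$w_{lk}=c\sum_{|I|=j-1,\ l\notin I}V(K_I,K_k,\bC)+c\sum_{|I|=j,\ l\notin I}V(K_I,\bC).$$
Now sum over $l$. A set of size $j-1$ misses $r+1$ indices, and a set of size $j$ misses $r$ indices.\qed

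\begin{theorem}\label{T:spectral}
(a) In the notation (\ref{E:notation}), the matrix $w=(w_{lk})$ satisfies $\rho(w)\leq nv$.

(b) If $U_1,\dots,U_n$ and the members of $\bC$ are regular, then $\rho(w)=nv$ if and only if $U_1,\dots,U_n$ are homothetic.
\end{theorem}
{\bf Proof.} The spectral radius depends continuously on the matrix, so we may take all the sets to be regular. Let $L$ be a Euclidean ball. Then all $y_l$ are positive. The positive matrix $b$ with the entries
$$b_{lk}=y_l^{-1}\,w_{lk}\,y_k$$
is conjugate to $w$. Dividing (\ref{E:pair}) by $y_ky_l$ we get
$$b_{lk}+b_{kl}\leq 2v\quad\mbox{ for all }k,l.$$
Let $x$ be a positive vector with $bx=\rho(w)x$. Then
\begin{equation}\label{E:chain}
\rho(w)\sum_k x_k^2=\frac12\sum_{k,l}(b_{lk}+b_{kl})\,x_kx_l\leq v\Big(\sum_kx_k\Big)^2\leq nv\sum_kx_k^2.
\end{equation}
This proves (a).

Suppose $\rho(w)=nv$. Then the first inequality in (\ref{E:chain}) is an equality. Since $x$ is positive, (\ref{E:pair}) is an equality for all $k,l$. By Lemma \ref{L:primitive} the bodies are homothetic.

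Conversely, let $U_k$ be a translate of $\lambda_kU$ for each $k$. Then $w_{lk}=v\lambda_k/\lambda_l$. This matrix has rank one and trace $nv$, so $\rho(w)=nv$.\qed

\begin{theorem}\label{T:orders}
Let $K_1,\dots,K_n$, $j$, and $\bC$ be as in Lemma \ref{L:product}.

(a) One has
$$\min_k s_{j-1}(K_k)\leq\frac{j}{n-j+1}\,s_j.$$

(b) Assume that the following numbers $z_l$ are positive and do not depend on $l$. For $j<n$ they are
$$z_l=\sum_{|I|=j,\ l\notin I}V(K_I,\bC).$$
For $j=n$ they are $z_l=V(K_{\hat l},L,\bC)$, where $L$ is any fixed convex compact set. Then
$$s_{j-1}\Big(\frac{K_1+\dots+K_n}{n}\Big)\leq\frac{j}{n-j+1}\,s_j.$$
\end{theorem}
{\bf Proof.} Take the sets $U_k$ of Lemma \ref{L:product}. By (\ref{E:column}) and Theorem \ref{T:spectral} there is $k$ with $\sum_lw_{lk}\leq nv$. By Lemma \ref{L:product} this means that
$$(r+1)\,s_{j-1}(K_k)+r\,s_j\leq n\,s_j.$$
Since $n-r=j$, part (a) follows.

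In (b) we use $L=\iota_2D$ if $j<n$. If $j=n$ then $U_k=K_k$, and we use the given $L$. In both cases $y_l=c\,z_l$ is positive and independent of $l$. So (\ref{E:pair}) reads $w_{lk}+w_{kl}\leq 2v$, and therefore $\sum_{k,l}w_{lk}\leq n^2v$. By Lemma \ref{L:product}
$$(r+1)\sum_k s_{j-1}(K_k)\leq nj\,s_j.$$
It remains to note that $s_{j-1}(\bullet)$ is Minkowski linear.\qed

\begin{theorem}\label{T:merris}
Let $A$ be a non-negative $n\times n$ matrix with all row sums equal to 1.

(a) The inequality (\ref{E:merris-j}) holds for every $1\leq j\leq n$.

(b) Suppose $A$ is positive. Then equality holds in (\ref{E:merris}) if and only if all the entries of $A$ are $1/n$.
\end{theorem}
{\bf Proof.} Let $K_1,\dots,K_n$ be the boxes given by the rows of $A$, and let $\bC$ consist of $n-j$ copies of the cube $[0,1]^n$. By Example \ref{EX:boxes} every mixed volume in $s_j$ and $s_{j-1}(K_k)$ is $1/n!$ times the permanent of a matrix with $n-j$ additional rows of ones. Expanding along these rows, and along the additional row coming from $K_k$, we get
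\begin{equation}\label{E:dictionary}
s_j=\frac{(n-j)!}{n!}\,\sigma_j(A),\qquad s_{j-1}(K_k)=\frac{(n-j)!}{n!}\sum_{i=1}^n a_{ki}\,\sigma_{j-1}(A^i).
\end{equation}
Since $\sum_ia_{ki}=1$, the last sum is at least $\min_i\sigma_{j-1}(A^i)$ for every $k$. Thus (a) follows from Theorem \ref{T:orders}(a). For $j=n$ we have $\sigma_{n-1}(A^i)=\sum_l\per A(l|i)$, and we obtain (\ref{E:merris}).

Now let $A$ be positive, and suppose that (\ref{E:merris}) is an equality. Take $U_k=K_k$ and $L=[0,1]^n$, with $\bC$ empty. By (\ref{E:dictionary}) every column sum $\sum_lw_{lk}=s_{n-1}(K_k)$ is at least $nv$. Hence $\rho(w)\geq nv$ by (\ref{E:column}).

All the $w_{lk}$ and $y_l$ are positive, so (\ref{E:chain}) applies. It shows that (\ref{E:pair}) is an equality for all $k,l$. Denote by $a_k$ the $k$th row of $A$. Theorem \ref{T:HR-per}, applied to $x=(1,\dots,1)$ and $\xi=y_ka_k-y_la_l$, gives $\xi=0$. So the rows are proportional, and having the same sum, they are all equal to one vector $(\alpha_1,\dots,\alpha_n)$.

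For such a matrix
$$\per A=n!\,\alpha_1\cdots\alpha_n,\qquad \sum_l\per A(l|i)=\frac{\per A}{\alpha_i}.$$
Thus equality in (\ref{E:merris}) is equivalent to $\max_i\alpha_i=1/n$, i.e. to $\alpha_1=\dots=\alpha_n=1/n$.\qed

\medskip

Part (b) of Theorem \ref{T:orders} has two consequences. The first one says that the Holens-\DJ okovi\'c inequality does hold for sufficiently symmetric matrices. For $j=n$ compare with the bound of Kenyon, Randall, and Sinclair \cite{krs} on near-perfect matchings in Cayley graphs.

\begin{corollary}
Let $A$ be doubly stochastic. Suppose that the pairs of a row and a column permutation which preserve $A$ act transitively on the rows (e.g. $A$ is circulant). Then (\ref{E:HD}) holds for all $1\leq j\leq n$.
\end{corollary}
{\bf Proof.} Take $K_k$ and $\bC$ as in the proof of Theorem \ref{T:merris}, and $L=[0,1]^n$. By the symmetry of $A$ the numbers $z_l$ do not depend on $l$. They are positive, because a doubly stochastic matrix has a positive generalized diagonal.

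The column sums of $A$ are 1 and $\sum_i\sigma_{j-1}(A^i)=(n-j+1)\,\sigma_{j-1}(A)$. So by (\ref{E:dictionary}) the conclusion of Theorem \ref{T:orders}(b) is (\ref{E:HD}).\qed

\medskip

The second consequence is the van der Waerden inequality for mixed volumes. The statement is due to Gurvits \cite{gurvits}, and only the proof is new.

\begin{corollary}\label{C:vdW}
Let $K_1,\dots,K_n\subset\RR^n$ be convex bodies. There exist $t_1,\dots,t_n>0$ with $t_1\cdots t_n=1$ such that
$$vol\Big(\frac{t_1K_1+\dots+t_nK_n}{n}\Big)\leq V(K_1,\dots,K_n).$$
\end{corollary}
{\bf Proof.} Let $T$ be the set of positive vectors $t$ with $t_1\cdots t_n=1$, and write $t^I=\prod_{i\in I}t_i$. For $j=n,n-1,\dots,1$ in turn we will choose a point $t^{(j)}\in T$ and put
$$M_j=\frac1n\sum_kt^{(j)}_kK_k.$$
Once $M_{j+1},\dots,M_n$ have been chosen, where $0\leq j\leq n$, define the function
$$p_j(t)=\binom nj^{-1}\sum_{|I|=j}t^I\,V(K_I,M_{j+1},\dots,M_n),\qquad t\in T.$$
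The functions $p_n=V(K_1,\dots,K_n)$ and $p_0=V(M_1,\dots,M_n)$ are constant.

For $j=n$ let $L$ be a ball, and take $t^{(n)}_l$ proportional to $V(K_{\hat l},L)$. Then the bodies $t^{(n)}_kK_k$ satisfy the assumption of Theorem \ref{T:orders}(b).

Let $1\leq j<n$. All the coefficients of $p_j$ are positive, and $\max_{|I|=j}t^I$ tends to infinity as $t$ leaves compact subsets of $T$. Hence $p_j$ has a minimum on $T$. Let $t^{(j)}$ be a minimum point. By the Lagrange multiplier rule, at this point the sum of the terms with $l\in I$ does not depend on $l$. The same then holds for the terms with $l\notin I$. So the bodies $t^{(j)}_kK_k$, with $\bC=(M_{j+1},\dots,M_n)$, again satisfy the assumption of Theorem \ref{T:orders}(b).

Since $\binom n{j-1}/\binom nj=j/(n-j+1)$, that theorem gives in both cases
$$\min_T p_{j-1}\leq p_{j-1}(t^{(j)})\leq p_j(t^{(j)})=\min_Tp_j.$$
Therefore $V(M_1,\dots,M_n)\leq V(K_1,\dots,K_n)$. By (\ref{E:geom-mean}) at least one of the bodies $M_j$ has volume at most $V(K_1,\dots,K_n)$.\qed

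\begin{theorem}\label{T:sum}
Let $K_1,\dots,K_n\subset\RR^n$ be convex bodies of volume at least 1, and let $m=V(K_1,\dots,K_n)$.

(a) For $1\leq p\leq n$ one has $vol(K_1+\dots+K_p)\leq(m+p-1)^n$.

(b) For $p=n$ equality holds if and only if, up to order and translations, the bodies are $mK,K,\dots,K$ with $vol(K)=1$.
\end{theorem}
{\bf Proof.} Put $S=K_1+\dots+K_n$ and $g=vol(S)^{1/n}$. Take $t$ as in Corollary \ref{C:vdW}. After renumbering the bodies we may suppose that $t_1$ is its smallest coordinate. Let $s=(t_2\cdots t_n)^{1/(n-1)}$, so that $t_1=s^{1-n}$. We have
$$\sum_kt_kK_k=t_1S+\sum_{k\geq2}(t_k-t_1)K_k.$$
The Brunn-Minkowski inequality, the assumption $vol(K_k)\geq1$, and the inequality of arithmetic and geometric means give
\begin{equation}\label{E:sum1}
n\,m^{1/n}\geq t_1g+\sum_{k\geq 2}(t_k-t_1)\geq t_1g+(n-1)(s-t_1).
\end{equation}
Dividing by $t_1$ and comparing the two means once more, we obtain
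\begin{equation}\label{E:sum2}
g-(n-1)\leq n\,m^{1/n}s^{n-1}-(n-1)s^n\leq m.
\end{equation}
This is (a) for $p=n$. For any $p$ and any numbering of the bodies, the Brunn-Minkowski inequality now gives
$$vol(K_1+\dots+K_p)^{1/n}\leq g-(n-p)\leq m+p-1.$$

The tuple $mK,K,\dots,K$ with $vol(K)=1$ clearly gives equality. Conversely, suppose $g=m+n-1$. Note that $m\geq1$ by (\ref{E:geom-mean}).

If $m=1$, then $n=g\geq\sum_k vol(K_k)^{1/n}\geq n$. So the bodies are homothetic and have volume 1, i.e. they are translates of each other.

If $m>1$, then all the inequalities in (\ref{E:sum1}) and (\ref{E:sum2}) are equalities. Hence
$$t_2=\dots=t_n=s=m^{1/n}>1>t_1.$$
It follows that $K_2,\dots,K_n$ have volume 1 and are homothetic to $S$. Thus they are translates of one body $K$ of volume 1, and $S$ is a translate of $(m+n-1)K$. Subtracting support functions, we see that $K_1$ is a translate of $mK$.\qed

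\begin{thebibliography}{99}
\bibitem{alesker} Alesker, S.; Kotrbat\'y's theorem on valuations and geometric inequalities for convex bodies. Israel J. Math. 247 (2022).
\bibitem{alexandrov} Alexandrov, A. D.; Zur Theorie der gemischten Volumina von konvexen K\"orpern IV. Mat. Sb. 3 (1938).
\bibitem{abs} Averkov, G.; Borger, C.; Soprunov, I.; Inequalities between mixed volumes of convex bodies: volume bounds for the Minkowski sum. Mathematika 66 (2020).
\bibitem{bkw} Bernig, A.; Kotrbat\'y, J.; Wannerer, T.; Hard Lefschetz theorem and Hodge-Riemann relations for convex valuations. arXiv:2312.12294.
\bibitem{cheon-wanless} Cheon, G.-S.; Wanless, I. M.; An update on Minc's survey of open problems involving permanents. Linear Algebra Appl. 403 (2005).
\bibitem{egorychev} Egorychev, G. P.; The solution of van der Waerden's problem for permanents. Adv. Math. 42 (1981).
\bibitem{esterov} Esterov, A.; Galois theory for general systems of polynomial equations. Compos. Math. 155 (2019).
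\bibitem{falikman} Falikman, D. I.; Proof of the van der Waerden conjecture on the permanent of a doubly stochastic matrix. Mat. Zametki 29 (1981).
\bibitem{gurvits} Gurvits, L.; A polynomial-time algorithm to approximate the mixed volume within a simply exponential factor. Discrete Comput. Geom. 41 (2009).
\bibitem{krs} Kenyon, C.; Randall, D.; Sinclair, A.; Approximating the number of monomer-dimer coverings of a lattice. J. Statist. Phys. 83 (1996).
\bibitem{kotrbaty} Kotrbat\'y, J.; On Hodge-Riemann relations for translation-invariant valuations. Adv. Math. 390 (2021).
\bibitem{kotrbaty-wannerer} Kotrbat\'y, J.; Wannerer, T.; On mixed Hodge-Riemann relations for translation-invariant valuations and Aleksandrov-Fenchel inequalities. arXiv:2011.10248.
\bibitem{van-lint} van Lint, J. H.; Notes on Egoritsjev's proof of the van der Waerden conjecture. Linear Algebra Appl. 39 (1981).
\bibitem{merris} Merris, R.; The permanent of a doubly stochastic matrix. Amer. Math. Monthly 80 (1973).
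\bibitem{minc} Minc, H.; Permanents. Addison-Wesley, 1978.
\bibitem{schneider} Schneider, R.; Convex bodies: the Brunn-Minkowski theory. Second edition. Cambridge University Press, 2014.
\bibitem{subramanian} Subramanian, P.; Somasundaram, K.; Some conjectures on permanents of doubly stochastic matrices. J. Discrete Math. Sci. Cryptogr. 19 (2016).
\bibitem{wanless} Wanless, I. M.; The Holens-\DJ okovi\'c conjecture on permanents fails! Linear Algebra Appl. 286 (1999).
\end{thebibliography}

\end{document}
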